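\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\begin{center}
{\Large\bf Speed of decay for passive scalars in homogeneous random flows:\\[3mm]
the locally and globally controlled regimes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We study the exponential rate $\gamma_\kappa$ at which the mean variance of a passive scalar with diffusivity $\kappa$ decays in a smooth, incompressible and statistically homogeneous flow on a torus. The flow is either renewing or white in time. Under two non-degeneracy conditions, we show that $\gamma_\kappa$ converges, as $\kappa\to0$, to the exact mean-square mixing rate of the inviscid equation. We also establish the two regimes predicted by Haynes and Vanneste \cite{HV}. In the first, the limit is determined by the Lagrangian stretching and is approached like $1/\log^2\kappa$, with an explicit constant. In the second, the limit is smaller and the error is bounded by a power of $\kappa$. The method adapts the change of measure used by Cardona-Tob\'on and Pardo \cite{CP} for branching processes in L\'evy environments. As an application, we exhibit a flow in each regime.
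\end{abstract}

\section{Introduction and main results}

A passive scalar is a quantity, such as the concentration of a dye, that is carried by an incompressible velocity field $u$ and has no influence on it. It solves
\begin{equation}\label{pde}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{equation}
Stirring moves the variance of $\theta$ to small scales, and diffusion destroys it at the scale $\sqrt\kappa$. In smooth random flows the variance is seen to decay exponentially, at a rate that appears to have a positive limit as $\kappa\to0$; see Pierrehumbert \cite{P}.

Two explanations of this limit have been proposed. Antonsen et al.\ \cite{AFOG}, Son \cite{S} and Balkovsky and Fouxon \cite{BF} attribute it to the rare trajectories along which stretching is weak. Fereday et al.\ \cite{FHWV} and Schekochihin et al.\ \cite{SHC} found models where it is set by a mode living at the scale of the domain. Haynes and Vanneste \cite{HV} reconciled these views through formal asymptotics and numerics for planar renewing and white-in-time flows. They predicted a \emph{locally controlled} regime, where the stretching theory is exact up to a correction of order $1/\log^2\kappa$, and a \emph{globally controlled} regime, where it fails and the correction is a power of $\kappa$.

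On the rigorous side, exponential mixing and decay at a rate bounded below uniformly in $\kappa$ are known for many flows. See Bedrossian et al.\ \cite{BBP1,BBP2} for stochastic Navier--Stokes, Blumenthal et al.\ \cite{BCG} and Cooperman et al.\ \cite{CIS} for Pierrehumbert's flow, and Gess and Yaroslavtsev \cite{GY} and Luo et al.\ \cite{LTZ} for white-in-time flows. Chemnitz and Chemnitz \cite{CC} bound the almost sure rate from above for a white-in-time flow. These works give bounds on the rate and not its value. Exact mixing rates were computed by Coti Zelati et al.\ \cite{CDG} for self-similar fields on $\R^d$, where there is no outer scale. As far as we know, neither the existence of the limit on a torus nor the predictions of \cite{HV} have been proved.

Here we prove that the limit exists and identify it, in every dimension and for both classes of flows considered in \cite{HV}. We give a criterion for each regime, prove the logarithmic law with its constant, and obtain the power-law bound.

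Our starting point is that the mean variance is a survival probability. For white-in-time flows and the initial condition $e^{ik\cdot x}$, it equals
\begin{equation}\label{expfun}
\mathbf E_k\Big[\exp\Big\{-2\kappa\int_0^t|K_\tau|^2\,\dd\tau\Big\}\Big],
\end{equation}
where $K$ is a Markov chain of wave vectors and $\log|K|$ resembles a L\'evy process. Cardona-Tob\'on and Pardo \cite{CP} study the survival of a branching process in a subcritical L\'evy environment, which is also governed by an exponential functional. In the intermediate regime, they apply the Esscher transform under which the environment oscillates, and show that only paths with a low running supremum contribute. We use the same idea. After the transform, the exponential functional acts as a barrier for $\log|K|$ at height $\frac12\log(1/\kappa)$. The new difficulty is a second boundary at the smallest wave vectors, where $K$ is not close to any linear process. Whether this boundary repels or traps the tilted chain decides the regime.

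Some other ingredients have earlier sources. The chain $K$ appears in \cite{LTZ}. Eigenfunctions of the linearised flow are used as Fourier weights, for small exponents, by Bedrossian, Flynn and Punshon-Smith \cite{BFP}, and a related estimate is due to DeWitt and Dolgopyat \cite{DD}. The classification of non-negative matrices that we use is that of Vere-Jones \cite{VJ}. Trigonometric test functions are classical for walks in a strip, and a profile of this type underlies the formal calculation in \cite{HV}.

\subsection{Preliminaries}

Let $\mathbb T$ be a flat torus of dimension $d\ge2$ with normalised Lebesgue measure, and let $\K$ be its set of non-zero wave vectors. We choose the unit of length so that $|k|\ge1$ on $\K$. Scalars are complex valued with zero mean. We write $\|\theta\|_{H^m}^2=\sum_{k\in\K}|k|^{2m}|\hat\theta(k)|^2$ and $\|\theta\|=\|\theta\|_{H^0}$. The velocity belongs to one of two classes.

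\begin{itemize}
\item[(R)] \emph{Renewing flows.} The restrictions of $u$ to the time intervals $[n,n+1)$ are i.i.d.\ and divergence free. Their law is invariant under spatial translations, and each spatial derivative is bounded by a deterministic constant.
\item[(W)] \emph{White-in-time flows.} For finitely many $\mathbf j_i\in\K$ and $\mathbf a_i\perp\mathbf j_i$,
\[
u=\sqrt2\sum_i\mathbf a_i\big(\cos(\mathbf j_i\cdot x)\,\dot W^i_t+\sin(\mathbf j_i\cdot x)\,\dot{\widetilde W}{}^i_t\big),
\]
with independent standard Brownian motions, and \eqref{pde} is read in the Stratonovich sense.
\end{itemize}

In both cases $u$ generates volume preserving diffeomorphisms $\varphi_t$. The $C^m$ norms of $\varphi_t$ and $\varphi_t^{-1}$ have moments of all orders, uniformly for $t\le 1$; see Kunita \cite{Ku} for class (W). Wave vectors are stretched by the matrices $M_t(x)=(D\varphi_t(x))^{-\top}$. By homogeneity, the law of this process does not depend on $x$, and $M_n=M_n(0)$ is a product of $n$ i.i.d.\ matrices of determinant one. Let $\mathbb S$ be the unit sphere of $\R^d$.

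\begin{assumption}\label{A1}
(i) There are $N\ge1$ and $\alpha,C>0$ such that, for $v,v'\in\mathbb S$, the laws of $M_Nv$ and $M_Nv'$ are within $C|v-v'|^\alpha$ in total variation.

(ii) For each $v\in\mathbb S$ and each non-empty open set $O\subset\R^d\setminus\{0\}$, there is $n\geq 1$ with $\mathbb P(M_nv\in O)>0$.
\end{assumption}

Under this assumption the limit
\[
\Lambda(s)=\lim_{n\to\infty}\frac1n\log\E\big[|M_nv|^{-s}\big]
\]
exists and does not depend on $v$. It is convex, vanishes at $0$ and $d$, and has a unique minimiser $s_*\in(0,d)$; see Lemma \ref{Lspec}. We put
\[
\gamma_*=-\Lambda(s_*)>0,\qquad \sigma^2=\Lambda''(s_*)>0 .
\]
The number $\gamma_*$ is the rate predicted by the stretching theory. If $d=2$, or in class (W), we have $s_*=d/2$.

Next, let $S_\kappa$ be the random solution operator of \eqref{pde} over $[0,1]$, with Fourier matrix $S_\kappa(l,k)$, and define
\[
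P_\kappa(k,l)=\E\big[|S_\kappa(l,k)|^2\big],\qquad k,l\in\K .
\]
Translating $u$ by $z$ multiplies $S_\kappa(l,k)$ by $e^{\pm i(k-l)\cdot z}$. Hence $\E[S_\kappa(l,k)\overline{S_\kappa(l,k')}]=0$ for $k\ne k'$, and independence in time gives
\begin{equation}\label{chain}
\E\big[|\hat\theta_n(l)|^2\big]=\sum_{k\in\K}|\hat\theta_0(k)|^2P^n_\kappa(k,l).
\end{equation}
The matrix $P_\kappa$ is substochastic and $P_0$ is stochastic. For $\kappa>0$, the \emph{variance decay rate} is
\[
\gamma_\kappa=-\lim_{n\to\infty}\frac1n\log\sup_{\|\theta_0\|=1}\E\big[\|\theta_n\|^2\big].
\]
By \eqref{chain}, $e^{-\gamma_\kappa}$ is the spectral radius of $P_\kappa$ on $\ell^\infty(\K)$. Our second assumption excludes flows that confine the scalar to a subset of the Fourier modes.

\begin{assumption}\label{A2}
The matrix $P_0$ is irreducible.
\end{assumption}

The following inviscid quantity then does not depend on $k$:
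\[
\gamma_0=-\limsup_{n\to\infty}\frac1n\log P_0^n(k,k).
\]
We say that the flow is \emph{locally controlled} if
\begin{equation}\label{local}
\sum_{n\ge0}e^{\gamma_*n}P_0^n(k,k)<\infty
\end{equation}
for one, and hence every, $k$. We say that it is \emph{globally controlled} if $\gamma_0<\gamma_*$.

\subsection{Main results}

Assumptions \ref{A1} and \ref{A2} are in force in the next three theorems. The first holds in every regime.

\begin{theorem}[The limiting rate]\label{T1}
We have $0<\gamma_0\le\gamma_*$ and
\[
\lim_{\kappa\downarrow0}\gamma_\kappa=\gamma_0 .
\]
Moreover, if $\kappa=0$, then for every non-zero $\theta_0\in L^2$ and every $m>0$,
\[
-\lim_{n\to\infty}\frac1n\log\E\big[\|\theta_n\|^2_{H^{-m}}\big]=\min\big\{\gamma_0,\,-\Lambda(2m\wedge s_*)\big\}.
\]
\end{theorem}

Thus the limit of the decay rates is the inviscid mixing rate in any $H^{-m}$ with $m\ge s_*/2$. The next result is the logarithmic law.

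\begin{theorem}[Locally controlled regime]\label{T2}
If \eqref{local} holds, then $\gamma_0=\gamma_*$ and
\[
\lim_{\kappa\downarrow0}\,(\gamma_\kappa-\gamma_*)\log^2\kappa=2\pi^2\sigma^2 .
\]
\end{theorem}

When $\gamma_0<\gamma_*$, the equation $\Lambda(s)=-\gamma_0$ has two roots $0<s_-<s_+<d$. Put $\varsigma=(s_+-s_-)/2$, and note that $\varsigma<1$ in the plane.

\begin{theorem}[Globally controlled regime]\label{T3}
If $\gamma_0<\gamma_*$, then $\gamma_\kappa-\gamma_0=O(\kappa^\beta)$ for every $\beta\in(0,1]$ with $\beta<\varsigma$. In class {\rm(W)} the exponent is sharp:
\[
\gamma_\kappa-\gamma_0=\kappa^{\min\{1,\varsigma\}+o(1)}\qquad\text{as }\kappa\downarrow0 .
\]
\end{theorem}

Finally, we show that both regimes occur. \emph{Pierrehumbert's flow} on $(\R/2\pi\mathbb Z)^2$ equals $(2A_1\sin(x_2+\zeta),0)$ during the first half of each unit time interval and $(0,2A_2\sin(x_1+\zeta'))$ during the second half. All the phases are independent and uniform. The \emph{hexagonal flow} is the planar flow of class (W) in which $\mathbf j_1,\mathbf j_2,\mathbf j_3$ are the unit vectors at angles $0,\pi/3,2\pi/3$, the set $\K\cup\{0\}$ is the lattice they generate, and $\mathbf a_i=\mathbf j_i^\perp$.

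\begin{theorem}[Two flows]\label{T4}
(i) Pierrehumbert's flow satisfies both assumptions for all $A_1,A_2>0$. If the product $A_1A_2$ is fixed and $A_2$ is small enough, it is globally controlled.

(ii) The hexagonal flow satisfies both assumptions and is locally controlled, with $\Lambda(s)=\frac38s(s-2)$. In particular,
\[
\gamma_\kappa=\frac38+\frac{3\pi^2+o(1)}{2\log^2\kappa}.
\]
\end{theorem}

\subsection{Comments about the results}

The rate $\gamma_\kappa$ is defined through the worst initial condition. If $P_\kappa$ is irreducible, which is automatic in class (W), every non-zero initial condition has this rate. This follows from \eqref{chain} and the bounded eigenvector $\phi_\kappa$ of Section \ref{Sglobal}, which is then strictly positive.

Three questions are not answered here. First, our results concern mean squares, and they do not identify almost sure rates. Second, the sharpness of the exponent in Theorem \ref{T3} is proved only in class (W). Third, in the borderline case where $\gamma_0=\gamma_*$ but \eqref{local} fails, we prove only Theorem \ref{T1}. There the lower boundary should be reflecting, so we expect the constant of Theorem \ref{T2} to be divided by four.

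\section{Proofs}

We write $r_\kappa=e^{-\gamma_\kappa}$ for $\kappa\in[0,1]$, $\lambda_s=e^{\Lambda(s)}$, $\lambda=\lambda_{s_*}$ and
\[
y=y(k)=\log|k|,\qquad \rho_\kappa(k)=\min\{1,\kappa|k|^2\}.
\]
The letters $c,C$ denote positive constants that do not depend on $k$, $n$ or $\kappa$.

We use the following form of the Krein--Rutman theorem \cite[Chapter V, \S4--5]{Sch}. Suppose that the spectral radius $r$ of a positive operator on a Banach lattice exceeds its essential spectral radius. Then the operator and its adjoint have non-negative eigenvectors with eigenvalue $r$. For an irreducible operator on $C(\mathbb S)$, this eigenvalue is algebraically simple and the eigenfunction is strictly positive.

\subsection{Preliminaries on the linearised flow}

\begin{lemma}\label{Lspec}
The function $\Lambda$ has the properties stated after Assumption \ref{A1}. For each real $s$ there is a positive H\"older function $h_s$ on $\mathbb S$ such that $w_s(k)=|k|^{-s}h_s(k/|k|)$ satisfies
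\[
\E[w_s(M_1k)]=\lambda_sw_s(k),\qquad k\in\R^d\setminus\{0\}.
\]
Near each real point, $\lambda_s$ and $h_s$ can be chosen holomorphic in $s$ and real for real $s$, with bounded H\"older norms. If $d=2$, or in class {\rm(W)}, then $\Lambda(s)=\Lambda(d-s)$.
\end{lemma}

\begin{proof}
The operator $T_sf(v)=\E[|M_1v|^{-s}f(M_1v/|M_1v|)]$ on $C(\mathbb S)$ is entire in $s$. Assumption \ref{A1}(i) and the Cauchy--Schwarz inequality give
\begin{equation}\label{holder}
|T_s^Nf(v)-T_s^Nf(v')|\le C\|f\|_\infty|v-v'|^{\alpha/2},
\end{equation}
locally uniformly in $s$. So $T_s^N$ is compact. For real $s$, the operator $T_s$ is positive and irreducible, and $T_s\one\ge c$. Its spectral radius $\lambda_s$ is therefore an isolated simple eigenvalue with an eigenfunction $h_s>0$. It follows that $\E[|M_nv|^{-s}]$ lies between two constant multiples of $\lambda_s^n$. Thus $\Lambda$ exists, and it is convex by H\"older's inequality.

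An isolated simple eigenvalue and its eigenfunction continue holomorphically \cite[Chapter VII]{Ka}. For nearby real $s$ the continued eigenfunction is positive, so its eigenvalue is $\lambda_s$. The H\"older bounds follow from \eqref{holder}.

If $\det M=1$, the map $v\mapsto Mv/|Mv|$ has Jacobian $|Mv|^{-d}$. Hence
\[
\int_{\mathbb S}|Mv|^{-s}\,\dd v=\int_{\mathbb S}|M^{-1}v|^{s-d}\,\dd v ,
\]
and $\Lambda(d)=0=\Lambda(0)$. This also gives the symmetry. Indeed, $M$ and $M^{-1}$ have the same singular values when $d=2$, and in class (W) the matrices $M_n$ and $M_n^{-1}$ have the same law by time reversal.

Choose $s_*\in(0,d)$ with $\Lambda'(s_*)=0$. It remains to prove that $\sigma^2>0$, which makes the minimiser unique. Put $w=w_{s_*}$ and, for small complex $\beta$,
\begin{equation}\label{psi}
\psi_\beta=\frac{w_{s_*-\beta}}{w},\qquad \ell(\beta)=\frac{\lambda_{s_*-\beta}}{\lambda}.
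\end{equation}
The Esscher transform $\widetilde Tf(k)=\E[(wf)(M_1k)]/(\lambda w(k))$ is a Markov kernel, and $\widetilde T\psi_\beta=\ell(\beta)\psi_\beta$. We may write
\[
\psi_\beta=\exp\{\beta V+\tfrac12\beta^2\chi_2+O(\beta^3)\},\qquad V=y+\chi_1,
\]
where $\chi_1,\chi_2$ are continuous functions of the direction. Comparing powers of $\beta$ gives
\[
\widetilde TV=V,\qquad \widetilde TV^2-V^2=\sigma^2+\chi_2-\widetilde T\chi_2 .
\]
Suppose that $\sigma^2=0$. Then $\widetilde T\chi_2\le\chi_2$, so $\chi_2$ is constant by the minimum principle and Assumption \ref{A1}(ii). Hence $V(M_nv)=V(v)$ almost surely. This keeps $|M_nv|$ bounded, contrary to Assumption \ref{A1}(ii).
\end{proof}

\subsection{The energy spectrum}

In class (W), let $K$ be the Markov chain on $\K$ with generator
\begin{equation}\label{gen}
\mathcal Af(k)=\sum_i(\mathbf a_i\cdot k)^2\big(f(k+\mathbf j_i)+f(k-\mathbf j_i)-2f(k)\big).
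\end{equation}
The rates are symmetric, and jumps to $0$ have rate zero. Taylor's formula gives $\mathcal A|k|^p\le C|k|^p$ for every real $p$. So $K$ does not explode, and
\begin{equation}\label{Kmom}
\mathbf E_k[|K_t|^p]\le C|k|^p,\qquad t\le1 .
\end{equation}
By It\^o's formula, $\E[|\hat\theta_t(\cdot)|^2]$ solves the forward equation of $\mathcal A-2\kappa|k|^2$, as in \cite{LTZ}. It dominates the minimal solution and obeys the same mass balance, so the two coincide. Therefore
\begin{equation}\label{FK}
P_\kappa(k,l)=\mathbf E_k\big[e^{-2\kappa\mathcal I};K_1=l\big],\qquad \mathcal I=\int_0^1|K_t|^2\,\dd t,
\end{equation}
which also proves \eqref{expfun}.

\begin{lemma}\label{Lmom}
In both classes, for every real $p$ and every $q\ge0$,
\begin{align}
\sum_lP_\kappa(k,l)|l|^p&\le C|k|^p\min\{1,(\kappa|k|^2)^{-q}\},\label{mom}\\
\sum_l|P_\kappa(k,l)-P_0(k,l)|\,|l|^p&\le C|k|^p\rho_\kappa(k).\label{diff}
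\end{align}
\end{lemma}

\begin{proof}
In class (W), use \eqref{Kmom}, \eqref{FK} and the Markov property. The relevant inequalities are $1-e^{-2\kappa\mathcal I}\le2\kappa\mathcal I$ and, by Jensen's inequality,
\[
e^{-2\kappa\mathcal I}\le C(\kappa\mathcal I)^{-q}\le C\kappa^{-q}\int_0^1|K_t|^{-2q}\,\dd t .
\]

In class (R), the solution operators over subintervals of $[0,1]$ are bounded on $H^m$ for every $m\in\mathbb Z$, uniformly in $\kappa$. For $m\ge0$ this is the usual energy estimate, and for $m<0$ it follows by duality. This gives \eqref{mom} for $q=0$ and $p\in2\mathbb Z$. Duhamel's formula gives
\[
\|(S_\kappa-S_0)e^{ik\cdot x}\|_{H^m}\le C\kappa|k|^{m+2},
\]
and the Cauchy--Schwarz inequality yields \eqref{diff} for $p\in2\mathbb Z$. Other values of $p$ follow from $z^p\le z^{2m}+z^{-2m}$, where $z=|l|/|k|$ and $2m\ge|p|$.

Now let $\theta_0=e^{ik\cdot x}$, $X(t)=\|\theta_t\|^2$ and $m\ge1$. Since $\|\theta_t\|_{H^{-m}}\le C|k|^{-m}$, interpolation gives
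\[
X'=-2\kappa\|\theta_t\|^2_{H^1}\le-c\kappa|k|^2X^{1+1/m}.
\]
Hence $P_\kappa\one(k)\le C(\kappa|k|^2)^{-m}$. The general case of \eqref{mom} follows by the Cauchy--Schwarz inequality.
\end{proof}

The next lemma compares $P_\kappa$ with the linearised flow. In class (R), this is where the exponential functional appears.

\begin{lemma}\label{Lwkb}
There is $a>0$ such that, for each $s\in[0,d]$,
\begin{align}
|P_0w_s-\lambda_sw_s|&\le C|k|^{-\operatorname{Re}s-a},\label{approx}\\
P_\kappa w_s&\le\big(\lambda_s-c\rho_\kappa+C|k|^{-a}\big)w_s .\label{gain}
\end{align}
The bound \eqref{approx} also holds uniformly for complex $s$ near $s_*$.
\end{lemma}

\begin{proof}
Fix $B\ge1$. Suppose first that $\kappa=0$, or that we are in class (R) and $\kappa|k|^2\le B$. Let $\theta_0=e^{ik\cdot x}$ and put
\[
\Phi_t=k\cdot\varphi_t^{-1},\qquad \mathcal D_t(\varphi_t(x))=\exp\Big\{-\kappa\int_0^t|M_\tau(x)k|^2\,\dd\tau\Big\}.
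\]
Then $\nabla\Phi_t(\varphi_t(x))=M_t(x)k$. The function $\mathcal D_te^{i\Phi_t}$ solves \eqref{pde} up to the error
\[
\kappa\big(2i\nabla\mathcal D\cdot\nabla\Phi+i\mathcal D\Delta\Phi+\Delta\mathcal D\big)e^{i\Phi}=O(\kappa|k|)=O(1/|k|),
\]
with constants depending on $B$. As the equation contracts $L^2$, we get $\|\theta_1-\mathcal D_1e^{i\Phi_1}\|\le C/|k|$. Parseval's identity and Taylor's formula now give, for $\xi\in\R^d$,
\begin{align*}
\sum_lP_\kappa(k,l)e^{i\xi\cdot l/|k|}&=\E\int_{\mathbb T}\theta_1(x+\xi/|k|)\overline{\theta_1(x)}\,\dd x\\
&=\E\big[e^{-2\kappa I}e^{i\xi\cdot M_1k/|k|}\big]+O\big((1+|\xi|)^2/|k|\big),
\end{align*}
where $I=\int_0^1|M_tk|^2\,\dd t$. By Fourier inversion, for $f\in C_c^\infty(\R^d)$,
\begin{equation}\label{smooth}
\Big|\sum_lP_\kappa(k,l)f\Big(\frac l{|k|}\Big)-\E\Big[e^{-2\kappa I}f\Big(\frac{M_1k}{|k|}\Big)\Big]\Big|\le\frac C{|k|}\int(1+|\xi|)^2|\hat f(\xi)|\,\dd\xi .
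\end{equation}

Cut $w_s$ off outside $\{\delta\le|x|\le1/\delta\}$, and mollify it at a scale equal to a large power of $\delta$. Since $h_s$ is H\"older, this produces $f$ with
\[
|w_s-f|(x)\le C\delta\big(|x|^{d+2}+|x|^{-d-2}\big),\qquad \int(1+|\xi|)^2|\hat f(\xi)|\,\dd\xi\le C\delta^{-n_1},
\]
where $n_1$ depends only on $d$ and $\alpha$. Take $a=1/(n_1+1)$ and $\delta=|k|^{-a}$. From \eqref{mom}, \eqref{smooth} and homogeneity,
\begin{equation}\label{wkb}
P_\kappa w_s(k)=\E\big[e^{-2\kappa I}w_s(M_1k)\big]+O\big(|k|^{-\operatorname{Re}s-a}\big).
\end{equation}
The case $\kappa=0$ is \eqref{approx}.

In class (R) we have $I\ge c|k|^2$, so \eqref{wkb} gives \eqref{gain} for $\kappa|k|^2\le B$. If $B$ is large, \eqref{mom} gives $P_\kappa w_s\le\lambda_sw_s/2$ for the remaining $k$.

In class (W), \eqref{Kmom} and Jensen's inequality give $\mathbf E_k[\mathcal I^{-1}]\le C|k|^{-2}$. By Markov's inequality,
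\begin{equation}\label{event}
\mathbf P_k\big(\mathcal I\ge c|k|^2,\ |K_1|\le C|k|\big)\ge1/2
\end{equation}
for suitable constants. Thus \eqref{FK} gives $P_0w_s-P_\kappa w_s\ge c\rho_\kappa w_s$, and \eqref{gain} follows from \eqref{approx}.
\end{proof}

We also need a maximum principle.

\begin{lemma}\label{Lmax}
Let $r>0$ satisfy $\sum_nr^{-n}P_0^n(k,k)<\infty$. Let $A\subset\K$ be finite, and let $f>0$ satisfy $P_0f\le rf$ outside $A$. Then $G=\sum_nr^{-n}P_0^n\one_A$ satisfies $G\le Cf$ and $P_0G=r(G-\one_A)$.
\end{lemma}

\begin{proof}
By irreducibility $G$ is finite, so $G\le Cf$ on $A$ for some $C$. Outside $A$ the partial sums satisfy $G_0=0$ and $G_{n+1}=r^{-1}P_0G_n$. Hence $G_n\le Cf$ everywhere, by induction. The identity is immediate.
\end{proof}

\subsection{Locally controlled regime}

Throughout this subsection we assume \eqref{local}. We apply the Esscher transform to the energy spectrum by setting
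\[
R_\kappa F=\frac{P_\kappa(wF)}{\lambda w}.
\]
The bounds \eqref{mom} and \eqref{diff} hold for $R_\kappa$ as well. Put
\[
L=\tfrac12\log(1/\kappa),\qquad \ell_t=e^{-\sigma^2t^2/2}.
\]
The proof of Theorem \ref{T2} rests on three lemmas. The first constructs test functions that take account of the small wave vectors.

\begin{lemma}\label{Ltest}
Fix $\varepsilon\in(0,1)$. For all small $t>0$ there are real functions $F_+,F_-$ on $\K$ such that, with constants independent of $t$:
\begin{itemize}
\item[(i)] $\pm(\ell_tF_\pm-R_0F_\pm)\ge ct^2$ and $|F_\pm|\le Ce^y$ on $\K$;
\item[(ii)] for $y\le2\pi/t$, we have $F_\pm=t^{-1}\sin(ty)\mp\varepsilon y+O(1)$ and $F_+\ge t^{-1}\sin(ty)-\varepsilon y+1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: approximate eigenfunctions.} Recall \eqref{psi}, and let $\mathcal E_\beta=R_0\psi_\beta-\ell(\beta)\psi_\beta$. This is holomorphic in $\beta$ and real for real $\beta$. By \eqref{approx}, $|\mathcal E_\beta|\le Ce^{(\operatorname{Re}\beta-a)y}$.

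Fix a small $b\in(0,a/3)$. Then $|\mathcal E_\beta|\le Ce^{-by}$ for $|\beta|\le2b$. By Cauchy's estimate, the same bound holds for $\partial_\beta\mathcal E_\beta$ when $|\beta|\le b$. Since $\ell'(0)=0$, we obtain
\begin{equation}\label{Vmart}
|R_0V-V|\le Ce^{-by}.
\end{equation}

We can write $\log\ell(\beta)=\sigma^2z(\beta)^2/2$, with $z$ holomorphic and $z(\beta)=\beta+O(\beta^2)$. Then $\beta(t)=z^{-1}(it)=it+O(t^2)$ satisfies $\ell(\beta(t))=\ell_t$. Let
\[
\Psi_t=t^{-1}\operatorname{Im}\psi_{\beta(t)} .
\]
As $\mathcal E_0$ is real,
\begin{equation}\label{sine}
|R_0\Psi_t-\ell_t\Psi_t|=t^{-1}\big|\operatorname{Im}(\mathcal E_{\beta(t)}-\mathcal E_0)\big|\le Ce^{-by}.
\end{equation}
Also $\psi_{\beta(t)}=\exp\{ity+O(t+t^2y)\}$. Hence $\Psi_t=t^{-1}\sin(ty)+O(1)$ for $y\le2\pi/t$, and $|\Psi_t|\le Ce^y$ everywhere.

\emph{Step 2: a bounded corrector.} Choose $\delta>0$ so that $g_1=1-\delta\psi_{-b}$ takes values in $[1/2,1]$. Since $\ell(-b)>1$ and $b<a$,
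\[
g_1-R_0g_1=\delta(\ell(-b)-1)\psi_{-b}+O(e^{-ay})\ge ce^{-by}
\]
outside a finite set $A$. By \eqref{local}, Lemma \ref{Lmax} applies with $r=\lambda$ and $f=wg_1$. It gives a bounded function $g_2=G/w\ge0$ with $g_2-R_0g_2=\one_A/w$. For large $C$, the function $g=g_1+Cg_2$ is bounded and satisfies
\begin{equation}\label{corr}
g\ge1/2,\qquad g-R_0g\ge ce^{-by}\quad\text{on }\K .
\end{equation}

\emph{Step 3: conclusion.} Define $F_\pm=\Psi_t\mp\varepsilon V\pm C_0g$. If $C_0$ is large, then (ii) and the growth bound in (i) hold. Moreover \eqref{Vmart}--\eqref{corr} give
\[
\pm(\ell_tF_\pm-R_0F_\pm)\ge e^{-by}+(1-\ell_t)(\varepsilon V-C_0g)\ge e^{-by}+(1-\ell_t)(\varepsilon y-C_1).
\]
For $y\ge(C_1+1)/\varepsilon$, the right-hand side is at least $1-\ell_t\ge ct^2$. For smaller $y$, it is at least a positive constant once $t$ is small.
\end{proof}

Fix $\eta\in(0,1/2)$; constants may now depend on $\eta$. If $Y\le2L$ and $y(k)\le Y-\eta L/2$, then \eqref{mom} with $p=6/\eta$ gives
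\begin{equation}\label{tail}
R_0\big(e^y\one_{\{y>Y\}}\big)(k)\le Ce^{p\,y(k)-(p-1)Y}\le Ce^{-L}.
\end{equation}
The next lemma bounds the contribution of the paths whose running supremum stays below the diffusive scale.

\begin{lemma}\label{Llow}
Let $t=(1+\eta)\pi/L$. For small $\kappa$, both $r_\kappa$ and $r_0$ are at least $\lambda\ell_t$.
\end{lemma}

\begin{proof}
Choose $\varepsilon$ such that $\sin x\le-2\varepsilon x$ on $[(1+\eta/4)\pi,(1+\eta)\pi]$. By Lemma \ref{Ltest}(ii), $F_-<0$ on $\{(1-\eta/2)L\le y\le L\}$ when $\kappa$ is small. Let
\[
F=\max\{F_-,0\}\,\one_{\{y\le(1-\eta/2)L\}}.
\]
This function has finite support, is at most $CL$, and is positive where $ty$ is close to $\pi/2$. It also satisfies $F\ge F_--Ce^y\one_{\{y>L\}}$.

On $\{F>0\}$, Lemma \ref{Ltest}(i), \eqref{tail} and \eqref{diff} give
\[
R_0F\ge\ell_tF+ct^2-Ce^{-L},\qquad |R_\kappa F-R_0F|\le CLe^{-\eta L}.
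\]
Hence, for small $\kappa$, we have $R_\kappa F\ge\ell_tF$ and $R_0F\ge\ell_tF$ on all of $\K$. Iterating the first inequality gives $r_\kappa\ge\lambda\ell_t$. The second gives $r_0\ge\lambda\ell_t$, because $F$ has finite support and $\limsup_nP_0^n(k,l)^{1/n}=r_0$ for all $k,l$.
\end{proof}

The last lemma shows that paths with a higher supremum do not change the rate at this order.

\begin{lemma}\label{Lup}
Let $t=(1-\eta)\pi/L$. For small $\kappa$, we have $r_\kappa\le\lambda\ell_t$.
\end{lemma}

\begin{proof}
Choose $\varepsilon$ such that $\sin x\ge2\varepsilon x$ on $[0,(1-\eta^2)\pi]$. Let $F=F_+$ on $\{y\le(1+\eta)L\}$ and $F=1$ elsewhere. By Lemma \ref{Ltest}(ii), $1\le F\le CL$, and $F\ge\varepsilon y$ on the first set. We claim that $R_\kappa F\le\ell_tF$.

If $y\ge(1+\eta/2)L$, then \eqref{mom} gives $R_\kappa F\le CLe^{-\eta L}\le\ell_tF$.

If $y\le(1+\eta/2)L$, then Lemma \ref{Ltest}(i) and \eqref{tail} give
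\[
R_0F\le\ell_tF-ct^2+Ce^{-L}.
\]
So it is enough to bound $R_\kappa F-R_0F$ from above by $o(t^2)$, uniformly on this set. For $y\le L/2$, \eqref{diff} gives the bound $CLe^{-L}$.

Suppose that $L/2\le y(k)\le(1+\eta/2)L$. For every $l\in\K$,
\[
|F(l)-F(k)|\le C\big(1+|y(l)-y(k)|\big)\le C\big(|l|/|k|+|k|/|l|\big).
\]
For $y(l)\le(1+\eta)L$, this follows from Lemma \ref{Ltest}(ii). For the other $l$, it follows from $F\le CL$ and $y(l)-y(k)\ge\eta L/2$. Using \eqref{diff}, and then \eqref{approx} and \eqref{gain} at $s_*$, we obtain
\begin{align*}
(R_\kappa F-R_0F)(k)&\le F(k)\,(R_\kappa\one-R_0\one)(k)+C\rho_\kappa(k)\\
&\le(C-c\varepsilon L)\rho_\kappa(k)+CLe^{-aL/2}.
\end{align*}
The first term is negative for small $\kappa$, and the second is $o(t^2)$. This proves the claim.

It follows that $P_\kappa^nw\le CL(\lambda\ell_t)^nw$. By \eqref{mom}, $P_\kappa\one\le C\kappa^{-s_*/2}w$. Hence $r_\kappa\le\lambda\ell_t$.
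\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Condition \eqref{local} implies $r_0\le\lambda$, and Lemma \ref{Llow} gives $r_0\ge\lambda$ on letting $\kappa\to0$. By Lemmas \ref{Llow} and \ref{Lup}, for small $\kappa$,
\[
(1-\eta)^2\frac{\pi^2\sigma^2}{2L^2}\le\gamma_\kappa-\gamma_*\le(1+\eta)^2\frac{\pi^2\sigma^2}{2L^2}.
\]
Since $4L^2=\log^2\kappa$ and $\eta$ is arbitrary, the result follows.
\end{proof}

\subsection{The limiting rate}

We no longer assume \eqref{local}. If \eqref{local} fails, then $r_0\ge\lambda$ by the root test. So $r_0\ge\lambda$ in all cases.

\begin{lemma}\label{Lunif}
Let $s\in(0,d)$ and $r>\max\{r_0,\lambda_s\}$. There is $\kappa_0>0$ such that $P_\kappa^nw_s\le Cr^nw_s$ for all $n$ and all $\kappa\in[0,\kappa_0]$.
\end{lemma}

\begin{proof}
Choose $s'\in(s,d)$ with $s'-s\le2$ and $\lambda_{s'}<r$. By Lemma \ref{Lwkb}, there is a finite set $A$ such that $P_0w_{s'}\le rw_{s'}$ outside $A$ and
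\[
P_\kappa w_s\le(r-c)w_s+rC_0\one_A,\qquad\kappa\in[0,1].
\]
Lemma \ref{Lmax} gives $G\le Cw_{s'}$ with $P_0G=r(G-\one_A)$. By \eqref{diff},
\[
|P_\kappa G-P_0G|\le C\rho_\kappa|k|^{-s'}\le C\kappa^{(s'-s)/2}w_s .
\]
Hence $f=w_s+C_0G$ satisfies $P_\kappa f\le rf$ for small $\kappa$. Since $w_s\le f\le Cw_s$, the lemma follows.
\end{proof}

\begin{lemma}\label{Leig}
Let $s\in(0,d)$ satisfy $\lambda_s<r_0$. There are strictly positive $\nu$ and $\phi$ on $\K$ with
\[
\nu P_0=r_0\nu,\qquad \nu(w_s)<\infty,\qquad P_0\phi=r_0\phi,\qquad \phi\le Cw_s .
\]
\end{lemma}

\begin{proof}
Consider $\mu\mapsto\mu P_0$ on $\ell^1(\K,w_s)$. Its spectral radius is at most $r_0$ by Lemma \ref{Lunif}, and at least $r_0$ by the definition of $r_0$. By \eqref{approx}, deleting finitely many rows of $P_0$ leaves an operator of norm less than $r_0$. The Krein--Rutman theorem gives $\nu$ and $\phi$. They are strictly positive by irreducibility.
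\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We know that $\lambda\le r_0\le1$ and $\lambda<1$. Suppose that $r_0=1$. Lemma \ref{Leig} with $s=s_*$ then gives a positive function $\phi$, tending to zero at infinity, with $P_0\phi=\phi$. It attains its maximum, so it is constant because $P_0$ is stochastic and irreducible. This is impossible, and so $0<\gamma_0\le\gamma_*$.

Lemma \ref{Lunif} with $s=s_*$, together with $P_\kappa\one\le C\kappa^{-s_*/2}w$, gives $\limsup_{\kappa\downarrow0}r_\kappa\le r_0$. Conversely, $r_\kappa^n\ge P_\kappa^n(k,k)$, and $P_\kappa\to P_0$ entrywise by \eqref{diff}. Fatou's lemma gives $\liminf_{\kappa\downarrow0}r_\kappa\ge P_0^n(k,k)^{1/n}$ for every $n$. Hence $r_\kappa\to r_0$.

Now let $\kappa=0$, $s=2m$ and $f(l)=|l|^{-s}$. By \eqref{chain},
\[
\E\big[\|\theta_n\|_{H^{-m}}^2\big]=\sum_k|\hat\theta_0(k)|^2P_0^nf(k).
\]
Lemma \ref{Lunif}, applied at $s\wedge s_*$, shows that the exponential growth factor is at most $\max\{r_0,\lambda_{s\wedge s_*}\}$. It is at least $r_0$, since for every $n_0\geq 1$,
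\[
P_0^nf(k)\ge P_0^{n_0}(k,k)^{\lfloor n/n_0\rfloor}\min_{j<n_0}P_0^jf(k).
\]

It remains to obtain the lower bound $\lambda_s$ when $s<s_*$. Take $0<b<\min\{a,s_*-s\}$ and $F=w_s-C_0w_{s+b}$. By \eqref{approx},
\[
P_0F-\lambda_sF=C_0(\lambda_s-\lambda_{s+b})w_{s+b}+O\big(|k|^{-s-a}+C_0|k|^{-s-b-a}\big).
\]
Here $\lambda_s>\lambda_{s+b}$, and $|k|^b\ge cC_0$ on $\{F>0\}$. So the right-hand side is non-negative on that set if $C_0$ is large. Thus $F^+=\max\{F,0\}$ is non-zero and satisfies $P_0F^+\ge\lambda_sF^+$ and $F^+\le Cf$. By irreducibility, $\liminf_n(P_0^nf(k))^{1/n}\ge\lambda_s$ for every $k$.
\end{proof}

\subsection{Globally controlled regime}\label{Sglobal}

By \eqref{mom}, $P_\kappa$ is compact on $\ell^\infty$ for $\kappa>0$. Whenever $r_\kappa>0$, it therefore has a bounded eigenvector $\phi_\kappa\ge0$ with eigenvalue $r_\kappa$. By \eqref{mom} again, $\phi_\kappa$ decays faster than any power of $|k|$.

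\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1: the upper bound.} Choose $s_1$ such that $s_1$ and $s_1-2\beta$ both lie in $(s_-,s_+)$. Let $\nu$ be given by Lemma \ref{Leig} at $s_1-2\beta$.

Normalise $\phi_\kappa$ so that $\max\phi_\kappa/w_{s_1}=1$. At a maximiser we have $r_\kappa w_{s_1}\le P_\kappa w_{s_1}$. Since $r_\kappa\to r_0>\lambda_{s_1}$, \eqref{gain} shows that the maximiser lies in a fixed finite set for all small $\kappa$. Therefore $c\le\nu(\phi_\kappa)\le C$. We have the identity
\begin{equation}\label{pair}
(r_0-r_\kappa)\,\nu(\phi_\kappa)=\nu\big((P_0-P_\kappa)\phi_\kappa\big).
\end{equation}
Using \eqref{diff} and $\rho_\kappa\le(\kappa|k|^2)^\beta$, we deduce
\[
|r_0-r_\kappa|\le C\kappa^\beta\sum_k\nu(k)|k|^{2\beta-s_1}\le C\kappa^\beta .
\]

\emph{Step 2: lower bounds on the eigenvectors in class {\rm(W)}.} Here $P_\kappa\le P_0$, so $r_\kappa\le r_0$ by \eqref{pair}. Also $P_0$ is symmetric, so $P_0\nu=r_0\nu$. Fix $s\in(s_+,d)$, so that $\lambda_s>r_0$.

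By \eqref{diff} and Lemma \ref{Lwkb}, there are a finite set $A$ and $\delta>0$ with the following property. For small $\kappa$ and $R=\delta\kappa^{-1/2}$,
\[
P_\kappa w_s\ge r_\kappa w_s,\qquad P_\kappa w_{s_1}<r_\kappa w_{s_1}\qquad\text{on }\Omega=\{k\notin A:|k|\le R\}.
\]
For a large constant $C_0$, the function $f=w_s-C_0R^{s_1-s}w_{s_1}$ is non-positive for $|k|\ge R$. It satisfies $P_\kappa f\ge r_\kappa f$ on $\Omega$.

By Step 1, irreducibility and the convergence $P_\kappa\to P_0$, the function $\phi_\kappa$ is bounded below on $A$, uniformly in small $\kappa$. So $g=cf-\phi_\kappa$ is non-positive outside $\Omega$ for a small constant $c$. If $g/w_{s_1}$ had a positive maximum $\mu$, attained at $k\in\Omega$, then
\[
r_\kappa\mu w_{s_1}(k)=r_\kappa g(k)\le P_\kappa g(k)\le\mu P_\kappa w_{s_1}(k)<r_\kappa\mu w_{s_1}(k),
\]
which is absurd. Hence $\phi_\kappa\ge cf$. This gives $\phi_\kappa(k)\ge c|k|^{-s}$ for $|k|\le\delta'\kappa^{-1/2}$, with $\delta'>0$ fixed. The same argument with $\kappa=0$ and $R\to\infty$ gives $\nu(k)\ge c|k|^{-s}$ on $\K$.

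\emph{Step 3: conclusion.} By \eqref{FK}, \eqref{event} and Step 2, we have $(P_0-P_\kappa)\phi_\kappa(k)\ge c\kappa|k|^{2-s}$ for $|k|\le\delta''\kappa^{-1/2}$, with $\delta''>0$ fixed. All the terms in \eqref{pair} are non-negative, so
\[
r_0-r_\kappa\ge c\kappa\sum_{|k|\le\delta''\kappa^{-1/2}}|k|^{2-2s}\ge c\max\{\kappa,\kappa^{s-d/2}\}.
\]
By the symmetry in Lemma \ref{Lspec}, $s_+-d/2=\varsigma$. Letting $s\downarrow s_+$ completes the proof.
\end{proof}

\subsection{The two flows}

\begin{proof}[Proof of Theorem \ref{T4}(i)]
The matrix $M_1$ acts by the shear $v_2\mapsto v_2+Uv_1$, followed by $v_1\mapsto v_1+U'v_2$. Here $U$ and $U'$ are independent, with the arcsine laws on $[-A_1,A_1]$ and $[-A_2,A_2]$. Small shears of both signs generate $SL_2(\R)$ as a semigroup, which gives Assumption \ref{A1}(ii).

For part (i) of that assumption we use two properties of an arcsine variable $U$. An affine map within $\delta$ of the identity changes its law by at most $C\delta^{1/2}$ in total variation. Also $\E[|x+Ux'|^{-1/4}]\le C$ when $|(x,x')|$ is bounded below.

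Let $v,v'\in\mathbb S$ with $|v-v'|=\delta$. Use the same first shear for both vectors, and let $z$ be the new second coordinate of $v$. Couple the second shears so that the first coordinates agree. This fails with conditional probability at most $C(\delta/|z|)^{1/4}$. If $z'$ is the common first coordinate, couple the third shears so that the second coordinates agree. This fails with conditional probability at most $C(\delta/|z'|)^{1/4}$. Taking expectations gives Assumption \ref{A1}(i) with $N=2$ and $\alpha=1/4$.

By the Jacobi--Anger expansion,
\[
P_0(k,l)=J_{l_2-k_2}(A_1k_1)^2\,J_{l_1-k_1}(A_2l_2)^2 ,
\]
where $J_n$ is the Bessel function. Recall that $J_n(x)\ne0$ when $|n|\ge|x|>0$. Suppose that $k_1\ne0$ and $l_2\ne0$. For integers $p,q$, the path $k\to(q,p)\to l$ has weight
\[
J_{p-k_2}(A_1k_1)^2\,J_{q-k_1}(A_2p)^2\,J_{l_2-p}(A_1q)^2\,J_{l_1-q}(A_2l_2)^2 .
\]
Fix $p$ large. The first factor is positive, and so are the second and the fourth for all large $q$. With $n=l_2-p$,
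\[
\sqrt{\pi A_1q/2}\;J_n(A_1q)=\cos(A_1q-n\pi/2-\pi/4)+o(1).
\]
If this tended to zero along the integers $q$, then $e^{2iA_1q}$ would converge to $\pm i$, which is impossible. So the third factor is positive for infinitely many $q$. Finally, a state with $k_1=0$ leads in one step to a state with $k_1\ne0$. A state with $l_2=0$ is reached in one step from $(l_1,p)$, for $p$ large. This proves Assumption \ref{A2}.

Conjugation by a diagonal matrix shows that $\Lambda$, and hence $\lambda<1$, depends only on $A_1A_2$. On the other hand, for $k=(0,1)$ we have $r_0\ge P_0(k,k)=J_0(A_2)^2$. This tends to $1$ as $A_2\to0$, so $r_0>\lambda$ for small $A_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(ii)]
The process $M_tk$ is the diffusion with generator $\sum_i(\mathbf j_i^\perp\cdot k)^2(\mathbf j_i\cdot\nabla)^2$, which is elliptic on $\R^2\setminus\{0\}$. Interior parabolic regularity and the positivity of its transition density give Assumption \ref{A1}. The chain \eqref{gen} crosses every edge of the triangular lattice that does not lie on a line through the origin. These edges connect $\K$, which gives Assumption \ref{A2}.

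Let $\omega_i$ be the angle between $k$ and $\mathbf j_i$. Then
\begin{equation}\label{trig}
\sum_i\sin^2\omega_i=\frac32,\quad \sum_i\sin^2\omega_i\cos^2\omega_i=\frac38,\quad \sum_i\sin^2\omega_i\cos^4\omega_i=\frac{6-3\cos6\omega_1}{32}\le\frac9{32}.
\end{equation}
By the first two identities, the generator of the diffusion multiplies $|k|^{-s}$ by $\frac38s(s-2)$. So $\Lambda(s)=\frac38s(s-2)$, $\gamma_*=3/8$ and $\sigma^2=3/4$.

We claim that $f(k)=(|k|^2+3/2)^{-1/2}$ satisfies
\begin{equation}\label{super}
\mathcal Af+\tfrac38f<0\qquad\text{on }\K .
\end{equation}
Given this, $P_0f<\lambda f$ everywhere. Telescoping gives $\sum_n\lambda^{-n}P_0^n(f-\lambda^{-1}P_0f)\le f$, and \eqref{local} follows.

Put $n=|k|^2$, so that $n=1$ or $n\ge3$. If $n=1$, then
\[
\mathcal Af+\tfrac38f=\Big(\frac32\Big(\frac{\sqrt5}3-1\Big)+\frac38\Big)f<0,
\]
because $\sqrt5/3<3/4$. If $n\ge3$, put
\[
q=n+\tfrac52,\qquad z=n/q\in(\tfrac12,1),\qquad x=4n/q^2=\tfrac85z(1-z).
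\]
The binomial series of $(1-\tau)^{-1/2}$ has positive decreasing coefficients. Therefore
\begin{gather*}
\frac{\sqrt q}2\big(f(k+\mathbf j_i)+f(k-\mathbf j_i)\big)\le1+\frac38x\cos^2\omega_i+\frac{35}{128}\frac{x^2\cos^4\omega_i}{1-x},\\
\sqrt q\,f(k)\ge1+\frac1{2q}+\frac3{8q^2}.
\end{gather*}
Inserting these bounds and \eqref{trig} in \eqref{gen}, and using $1-z=5/(2q)$, we get
\begin{align*}
\sqrt q\,\big(\mathcal Af+\tfrac38f\big)&\le\frac38-\Big(3n-\frac38\Big)\Big(\frac1{2q}+\frac3{8q^2}\Big)+\frac9{32}nx+\frac{315}{2048}\frac{nx^2}{1-x}\\
&=\frac1q\Big(\frac98-\frac{63}{16}z+\frac9{64q}+\frac{315}{128}\frac{z^3}{1-x}\Big).
\end{align*}
Moreover,
\[
\big(\tfrac85z-\tfrac12\big)(1-x)-z^3=\big(z-\tfrac12\big)\big(1.56z^2-2.58z+1.11\big)+0.055>0,
\]
since the quadratic has negative discriminant. Thus $z^3/(1-x)\le\frac85z-\frac12$, and
\[
q^{3/2}\big(\mathcal Af+\tfrac38f\big)\le-\frac{27}{256}+\frac9{64q}<0 .
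\]
This proves \eqref{super}. The expansion of $\gamma_\kappa$ now follows from Theorem \ref{T2}.
\end{proof}

\end{document}
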